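\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}{Proposition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\n}{\mathbf n}
\newcommand{\m}{\mathbf m}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Res}{\mathcal R}
\newcommand{\En}{\mathcal E}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Global weak solutions for a three-dimensional wave system modeling nematic liquid crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the global existence of finite energy weak solutions to the full Oseen--Frank wave system for a unit director field on $\R^3$, when the three elastic constants are not all equal. The initial data may be large, need no symmetry, and may contain point defects. The solutions are continuous in the energy space, and their total energy equals the initial energy outside an arbitrarily short initial interval. For a dense set of finite energy data there are infinitely many global solutions whose total energy is constant for all time. The existing large data theory treats one space dimension, or equal constants, where the system is the wave map equation. The proof has two main parts. First, a friction acting only where the angular velocity is largest restores compactness, at the price of an error that is small in $L^1$. Second, this error is removed by convex integration, using high frequency waves trapped in thin waveguides.
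\end{abstract}

\section{Introduction}

This paper concerns the Cauchy problem for the variational wave system
\begin{equation}\label{sys}
\n\times\Big(\n_{tt}-\sum_{j=1}^3\p_j\frac{\p W_{OF}}{\p p_j}+\frac{\p W_{OF}}{\p \n}\Big)=0,\qquad |\n|=1,\qquad t>0,\quad x\in\R^3 .
\end{equation}
Here $p_j$ stands for $\p_j\n$, and
\[
W_{OF}(\n,\nabla\n)=\frac\alpha2(\nabla\cdot\n)^2+\frac\beta2\big(\n\cdot(\nabla\times\n)\big)^2+\frac\gamma2\big|\n\times(\nabla\times\n)\big|^2
\]
is the Oseen--Frank density, with splay, twist and bend constants $\alpha,\beta,\gamma>0$. The initial data $(\n,\n_t)|_{t=0}=(\n_0,\n_1)$ satisfy
\begin{equation}\label{ID}
|\n_0|=1,\qquad \n_0\cdot\n_1=0,\qquad \nabla\n_0,\ \n_1\in L^2(\R^3).
\end{equation}
The distance between two data is the $H^1\times L^2$ norm of their difference. We write $\p=(\p_t,\nabla)$ and
\[
E[\n](t)=\int_{\R^3}\Big(\frac12|\n_t|^2+W_{OF}(\n,\nabla\n)\Big)dx ,
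\]
and we denote the energy of the data by $E_0$.

System \eqref{sys} is the Euler--Lagrange equation of the action $\iint(\frac12|\n_t|^2-W_{OF})\,dx\,dt$. It describes orientation waves in a nematic director field with rotational inertia and no damping \cite{HS,AH}. Unless the three constants coincide, the wave speeds depend on $\n$. The system is then quasilinear, and it contains terms that are quadratic in $\nabla\n$ and are not weakly continuous. For this reason the energy bound does not allow one to pass to the limit in approximate solutions.

\begin{Definition}\label{def_weak}
A {\bf global weak solution} is a map $\n:[0,\infty)\times\R^3\to\Sp$ such that $t\mapsto\p\n(t)$ is weakly continuous in $L^2$, $(\n,\n_t)(0)=(\n_0,\n_1)$, and
\begin{equation}\label{weak}
\iint\Big(-\n_t\cdot\varphi_t+\sum_j\frac{\p W_{OF}}{\p p_j}\cdot\p_j\varphi+\frac{\p W_{OF}}{\p\n}\cdot\varphi\Big)dx\,dt=0
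\end{equation}
for all $\varphi=\n\times\psi$ with $\psi\in C_c^\infty((0,\infty)\times\R^3;\R^3)$.
\end{Definition}

By approximation, \eqref{weak} then holds for every compactly supported $\varphi\in H^1\cap L^\infty$ tangent to $\n$. No defect measure appears in this definition.

\subsection{Existing results}

In one space dimension, smooth solutions can form cusps in finite time \cite{GHZ}. For planar directors, global conservative solutions were constructed by Bressan and Zheng \cite{BZ}. They are unique \cite{BCZ}, and they depend Lipschitz continuously on the data in a transport metric \cite{BC}. For directors in $\Sp$ and $\alpha=\beta$, the corresponding three theorems are due to Chen, Zhang and Zheng \cite{CZZ}, to Cai, Chen and Du \cite{CCD}, and to Cai, Chen and Shen \cite{CCS}. The last paper was the starting point of this work. Zhang and Zheng \cite{ZZ} proved existence for a one-dimensional system with two strictly ordered speeds. The construction of conservative solutions rests on energy dependent characteristic coordinates, which have no known analogue in several dimensions.

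In three dimensions, large data are covered when the constants are equal.

\begin{Theorem}[Wave maps \cite{Sh}]\label{thm_Sh}
If $\alpha=\beta=\gamma$, then finite energy data generate a global weak solution with $E[\n](t)\le E_0$.
\end{Theorem}

The proof uses the invariance of the energy under rotations of $\n$ alone, which puts the system in divergence form. This invariance is lost for unequal constants. For related scalar equations in several dimensions, almost global existence for small data is proved in \cite{DCL}, and radial blowup in \cite{HW}. Global measure-valued or dissipative solutions are known for other liquid crystal models \cite{FRSZ,La1}. To our knowledge, no global existence theorem for weak solutions of \eqref{sys} with large data was available for any choice of unequal constants.

\subsection{Our main results}

From now on we assume that
\begin{equation}\label{gen}
\alpha,\ \beta,\ \gamma\ \text{ are positive and not all equal.}
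\end{equation}
Data are called an \emph{equilibrium} if $\n_1=0$ and $\n(t)\equiv\n_0$ is a weak solution.

\begin{Theorem}[Global existence]\label{thm_main}
Assume \eqref{gen}. Let the data satisfy \eqref{ID} and
\begin{equation}\label{ID2}
\nabla^2\n_0,\ \nabla\n_1\in L^1(\R^3).
\end{equation}
For any $\eps,\tau>0$ there is a global weak solution with $\p\n\in C([0,\infty);L^2)$ and
\[
E[\n](t)=E_0\quad\text{for all }t\ge\tau,\qquad E_0\le E[\n](t)\le E_0+\eps\quad\text{for }0\le t\le\tau .
\]
If the data are not an equilibrium, there are infinitely many such solutions.
\end{Theorem}

Condition \eqref{ID2} holds for all smooth data that are constant outside a compact set. It also allows point defects of the form $x/|x|$. By Theorems \ref{thm_Sh} and \ref{thm_main}, such data have a global weak solution for every choice of positive elastic constants.

\begin{Theorem}[Exact conservation for dense data]\label{thm_dense}
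Assume \eqref{gen}. Arbitrarily close in $H^1\times L^2$ to any data satisfying \eqref{ID}, there are data that have infinitely many global weak solutions with $\p\n\in C([0,\infty);L^2)$ and with constant total energy on $[0,\infty)$.
\end{Theorem}

These results have limits. We do not know whether \eqref{ID2} can be dropped from Theorem \ref{thm_main}, or whether its existence statement holds with $\tau=0$. Also, our solutions conserve the total energy, but we do not claim the local energy law that is part of the one-dimensional notion of conservative solution.

The paper is organized as follows. Section 2 contains the algebraic structure and the main ideas. In Section 3 we show how to reduce the error of an approximate solution, and in Section 4 we iterate this step. Section 5 constructs approximate solutions, and Section 6 proves the two theorems. One longer calculation is placed in the appendix.

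\section{Basic setup and main ideas used to construct solutions}

We write $z=(t,x)$. Repeated indices are summed, with $i,j\in\{1,2,3\}$, $\mu,\nu\in\{0,1,2,3\}$ and $\p_0=\p_t$. The norm of $L^q(\R^3)$ is $\|\cdot\|_q$.

Let $k_0=\min\{\alpha,\beta,\gamma\}$ and
\[
W=\frac{k_0}2|\nabla\n|^2+\frac{\alpha-k_0}2(\nabla\cdot\n)^2+\frac{\beta-k_0}2\big(\n\cdot(\nabla\times\n)\big)^2+\frac{\gamma-k_0}2|\n\times(\nabla\times\n)|^2 .
\]
For unit fields, $W-W_{OF}=\frac{k_0}2\big({\rm tr}(\nabla\n)^2-(\nabla\cdot\n)^2\big)$, which has zero integral. So we may replace $W_{OF}$ by $W$ in the energy and in \eqref{weak}. We regard $W(\n,p)$ as a polynomial, defined for all $\n\in\R^3$. It is a quadratic form in $p$, and $W\ge\frac{k_0}2|p|^2$. Expanding this form around the limit gives the following standard fact.

\medskip\noindent{\bf (L)} If, at a fixed time, unit fields satisfy $\n^i\to\n$ in $L^2_{loc}$ and $\p\n^i\rightharpoonup\p\n$ in $L^2$, then $E[\n]\le\liminf E[\n^i]$. If moreover $E[\n^i]\to E[\n]$, then $\p\n^i\to\p\n$ in $L^2$.
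\medskip

For $\varphi=\n\times\psi$, the left side of \eqref{weak} equals $\langle\Res[\n],\psi\rangle$, where the \emph{residual} is
\begin{equation}\label{res}
\Res[\n]=\p_t(\n_t\times\n)-\p_j(W_{p_j}\times\n)+T(\n,\nabla\n),\qquad T=W_\n\times\n+W_{p_j}\times p_j .
\end{equation}
The term $T$ is quadratic in $p$, and it vanishes when $\alpha=\beta=\gamma$. Let $P_\n=I-\n\otimes\n$. For unit fields we can write
\begin{equation}\label{res2}
\Res[\n]=\p_\mu\big(a^{\mu\nu}(\n)\p_\nu\n\big)+T(\n,\nabla\n),
\end{equation}
where $a^{00}v=v\times\n$, $a^{0j}=a^{j0}=0$ and $a^{ij}v=-(W_{p_ip_j}P_\n v)\times\n$. Note that $a^{\mu\nu}(\n)\n=0$ when $|\n|=1$.

By \eqref{gen} we can select a family of waves whose speed depends on $\n$. If $\alpha\ne\gamma$, set $k=\alpha$ and $\Pi(\n)\xi=P_\n\xi$ (splay waves). Otherwise set $k=\beta$ and $\Pi(\n)\xi=\n\times\xi$ (twist waves). In both cases $k\neq\gamma$. For $\zeta=(\omega,\xi)\in\R^{1+3}$ let
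\[
q(\n;\zeta)=\omega^2-k|\xi|^2-(\gamma-k)(\n\cdot\xi)^2 ,
\]
and let $q(\n;\zeta,\zeta')$ be the associated symmetric bilinear form.

\begin{Lemma}\label{lem_alg}
Let $|\n|=1$ and $r=\Pi(\n)\xi$. Then
\begin{gather}
a^{\mu\nu}(\n)\zeta_\mu\zeta_\nu\, r=q(\n;\zeta)\,r\times\n,\qquad 2W(\n,r\otimes\xi)=\big(\omega^2-q(\n;\zeta)\big)|r|^2,\label{symb}\\
T(\n,r\otimes\xi)=(\gamma-k)(\n\cdot\xi)\,|r|^2\,\xi\times\n .\label{torque}
\end{gather}
If $e\perp\n$ is a unit vector, then $a^{ij}(\n)e_ie_j\,(\n\times e)=-\beta e$.
\end{Lemma}

\begin{proof}
For $v\perp\n$ one computes
\[
2W(\n,v\otimes\xi)=\alpha(v\cdot P_\n\xi)^2+\beta\big(v\cdot(\n\times\xi)\big)^2+\gamma(\n\cdot\xi)^2|v|^2 .
\]
This form on $\n^\perp$ has the eigenvectors $P_\n\xi$ and $\n\times\xi$. The eigenvalues are $\alpha|P_\n\xi|^2+\gamma(\n\cdot\xi)^2$ and $\beta|P_\n\xi|^2+\gamma(\n\cdot\xi)^2$. This gives \eqref{symb} and the last assertion. It also gives
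\[
2W(\n,v\otimes\xi)=\big(k|\xi|^2+(\gamma-k)(\n\cdot\xi)^2\big)|v|^2\pm(\alpha-\beta)(v\cdot r')^2,
\]
where $r'$ is the eigenvector other than $r$. Now $\psi\cdot T(\n,r\otimes\xi)$ is the derivative of $W(\n,v\otimes\xi)$ at $v=r$ under the joint rotation $\dot\n=\n\times\psi$, $\dot v=v\times\psi$. The term $(v\cdot r')^2$ vanishes to second order there. So the derivative equals $(\gamma-k)(\n\cdot\xi)|r|^2\,\xi\cdot(\n\times\psi)$, which is \eqref{torque}.
\end{proof}

We now describe the difficulties and how they are resolved.

\paragraph{1.} By \eqref{torque}, a high frequency wave exerts a mean torque on its background. In three dimensions this torque takes every direction in $\n^\perp$ as $\xi$ varies. One may therefore try to cancel a residual by adding waves. Mean effects of orientation waves were studied formally in \cite{AH}, and a similar backreaction occurs in general relativity \cite{HL}.

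\paragraph{2.} A localized wave creates a transport error that is linear in its amplitude, whereas its torque is quadratic. We first concentrate the residual on thin sheets, where the wave can have a large gradient. This changes neither the $L^1$ norm of the residual nor the energy, to leading order. But it does change the wave speed, and the change is not negligible. Its sign turns out to be favorable: each sheet is a waveguide for exactly the wave that cancels its residual. We use the ground state of this waveguide. The remaining second harmonic has mean zero and is smaller than the concentrated residual, so it does not increase the $L^1$ norm to first order.

\paragraph{3.} Removing a residual costs an energy proportional to its $L^1$ norm. We therefore need global approximate solutions whose residual is small uniformly in time. We obtain them by adding a friction with dissipation rate $g\|\n_t\|_\infty$. It has $L^1$ norm at most $g$, and it forces $\n_t\in L^1_tL^\infty_x$. This bound excludes both oscillation and concentration in the limit.

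\paragraph{4.} The waves need a smooth background, but smooth maps into $\Sp$ are not dense in $H^1$ in three dimensions \cite{BeZ}. We use maps that are smooth off a small set. They come from a randomly perturbed radial projection, a version of the averaging device of \cite{HKL} that is uniform in time.

\medskip
The general framework of subsolutions and prescribed energy is that of De Lellis and Sz\'ekelyhidi \cite{DS}. See \cite{Wi,SW} for existence and density theorems for the Euler equations. The use of concentration to control linear errors follows Buckmaster and Vicol \cite{BV}. Convex integration has been applied to elastodynamics in \cite{MQ}. In \cite{QZ} it was applied to a semilinear wave equation with an error that, like ours, is not a divergence. The solutions there lie below the energy space.

\section{Reducing the residual of a regular map}

\begin{Definition}\label{def_reg}
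Let $I$ be an open interval. A map $\n:I\times\R^3\to\Sp$ is {\bf regular} if $\p\n\in C(I;L^2)$, $\Res[\n]\in C(I;L^1)$, and $\n$ is smooth on an open set $\Omega$ that has full measure in every time slice.
\end{Definition}

Fix an orthonormal basis of $\R^{1+3}$ with no vector parallel to the $t$-axis. A \emph{tilted cube} is a closed cube $Q$ with edges along this basis. Its boundary meets each time slice in a null set. We write $Q_t=\{x:(t,x)\in Q\}$ and $\mathsf e[\n]=\frac12|\n_t|^2+W(\n,\nabla\n)$.

\begin{Lemma}\label{lem_loc}
There are constants $\kappa\in(0,1)$ and $0<c_1<c_2$, depending only on $\alpha,\beta,\gamma$, with the following property. Let $\n$ be a smooth unit field near a point $z_0$. Let $f$ be a continuous vector field with $0\ne f(z_0)\perp\n(z_0)$. Then $z_0$ has a neighborhood $N$ such that the following holds for every tilted cube $Q\subset N$ and every $\eta>0$. There is a smooth unit field $\tilde\n$, equal to $\n$ outside a compact subset of the interior of $Q$, such that $|\tilde\n-\n|\le\eta$ and, for all $t$,
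\begin{gather}
\int_{Q_t}\big|\Res[\tilde\n]-\Res[\n]+f\big|\,dx\le(1-\kappa)\int_{Q_t}|f|\,dx+\eta,\label{loc1}\\
c_1\int_{Q_t}|f|\,dx-\eta\le\int_{Q_t}\big(\mathsf e[\tilde\n]-\mathsf e[\n]\big)dx\le c_2\int_{Q_t}|f|\,dx+\eta,\label{loc2}\\
\int_{Q_t}|\p\tilde\n-\p\n|^2dx\le c_2\int_{Q_t}|f|\,dx+\eta.\label{loc3}
\end{gather}
\end{Lemma}

\begin{proof}
{\bf Step 1. Two phases.} Write $z_0=(t_0,x_0)$ and put
\[
\bar\n=\n(z_0),\quad\bar f=f(z_0),\quad e=\frac{\bar f}{|\bar f|},\quad d=\bar\n\times e,\quad\bar\xi=\bar\n+{\rm sign}(k-\gamma)\,d,\quad h=-\frac{|\bar f|}\beta\,d .
\]
By the method of characteristics, near $z_0$ there are smooth functions $\phi$ and $y$ with
\[
q(\n;\p\phi)=0,\quad\phi_t>0,\quad\phi(t_0,x)=\bar\xi\cdot x,\qquad q(\n;\p\phi,\p y)=0,\quad y(t_0,x)=e\cdot x .
\]
Let $\zeta=(\omega,\xi)=\p\phi$, $r=\Pi(\n)\xi$ and $\tilde f=a^{\mu\nu}(\n)\p_\mu y\,\p_\nu y\,h$. Since $e$ is orthogonal to $\bar\n$ and $\bar\xi$, we have $\p y(z_0)=(0,e)$. Since $d\times\bar\n=e$, Lemma \ref{lem_alg} gives
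\begin{equation}\label{atz0}
|r|=1,\quad\omega^2=k+\gamma,\quad q(\n;\p y)=-k,\quad\tilde f=\bar f,\quad T(\n,r\otimes\xi)=-|\gamma-k|\,e\qquad\text{at }z_0 .
\end{equation}
We take $N$ so small that $\nabla\phi$ and $\nabla y$ do not vanish in $N$.

\smallskip\noindent{\bf Step 2. The waveguide and the wave.} The parameters will be fixed in the order
\[
\epsilon_0;\qquad Y_0,\,A,\,B;\qquad N;\qquad\chi_1,\,\chi;\qquad M;\qquad\delta .
\]
Here $\epsilon_0\in(0,1)$, $Y_0\ge1$ and $M\ge2$. The functions $A\in C_c^\infty(-Y_0,Y_0)$ and $B\in C_c^\infty(-Y_0-1,Y_0+1)$ are even and take values in $[0,1]$, with $B=1$ on $[-Y_0,Y_0]$. The cutoffs $\chi_1,\chi\in C_c^\infty({\rm int}\,Q)$ take values in $[0,1]$, with $\chi=1$ on ${\rm supp}\,\chi_1$. Put
\[
A^\sharp(Y)=A''(Y)-(Y^2-1)A(Y),
\]
and extend $A$, $A^\sharp$ and $B$ with period $M\int B$. Integrals of these functions are taken over one period. Let $V$ be the even periodic solution of $V''=MB-1$ with
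\[
V(Y)=\tfrac12(M-1)(Y^2-1)\qquad\text{for }|Y|\le Y_0 .
\]
Set
\[
c=\epsilon_0\big(M|\bar f|\big)^{1/2},\qquad\lambda_0=\Big(\frac{k\beta}{|\gamma-k|\,M|\bar f|}\Big)^{1/2},\qquad\lambda=\frac{\lambda_0}{\delta^2},\qquad Y=\frac y\delta,\qquad\theta=\lambda\phi .
\]
We define
\begin{equation}\label{ansatz}
\begin{gathered}
\m=\frac{\n+\delta^2\chi V(Y)h}{|\n+\delta^2\chi V(Y)h|},\qquad\Psi=\frac c{\lambda^2}\chi_1A(Y)\cos\theta,\\
w=\Pi(\m)\nabla\Psi,\qquad\tilde\n=\sqrt{1-|w|^2}\,\m+w .
\end{gathered}
\end{equation}
Since $w\perp\m$, this is a smooth unit field for small $\delta$, and $\tilde\n-\n=O(\delta^2)$.

Let $\sigma=\epsilon_0^2\chi_1^2A(Y)^2$. In Appendix \ref{app} we show that
\begin{align}
\p\tilde\n&=\p\n-c\chi_1A\cos\theta\;r\otimes\zeta+O(\delta),\label{exp1}\\
\Res[\tilde\n]-\Res[\n]+\chi\tilde f&=M|\bar f|\Big\{\chi Be+\sigma\Big(-\frac{|\gamma-k|}2e+\bar v\cos2\theta\Big)+Z\Big\}+O(\delta),\label{exp2}
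\end{align}
where $\bar v$ is a constant vector and
\begin{equation}\label{exp3}
|\bar v|\le C_0,\qquad|Z|\le\chi\Big(C_0\epsilon_0|A^\sharp|+\big(\vartheta+C'M^{-1/2}\big)B\Big).
\end{equation}
The constant $C_0$ depends only on $\alpha,\beta,\gamma$, and $C'$ is independent of $M$ and $\delta$. The number $\vartheta$ is independent of $\chi_1,\chi,M,\delta$, and it tends to zero as $N$ shrinks to $z_0$.

\smallskip\noindent{\bf Step 3. Averaging.} Let $H(z,Y,\theta)$ be continuous, compactly supported in $z\in N$, and periodic in $Y$ and $\theta$. Let $\langle H\rangle(z)$ be its mean. Then
\begin{equation}\label{avg}
\int H(z,y/\delta,\lambda\phi)\,dx\to\int\langle H\rangle(z)\,dx\qquad\text{as }\delta\to0,\text{ uniformly in }t .
\end{equation}
Indeed, by uniform approximation it suffices to consider one nonconstant Fourier mode with a smooth coefficient. The spatial gradient of its phase has size $\delta^{-1}$ or $\delta^{-2}$, so one integration by parts in $x$ proves \eqref{avg}.

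Where $\sigma\ne0$ we have $\chi B=1$. Using $|e+X|\le1+e\cdot X+\frac12|X|^2$, we fix $\epsilon_0$, depending only on $\alpha,\beta,\gamma$, so small that $|\gamma-k|\epsilon_0^2\le1$ and
\[
\Big|\chi Be+\sigma\Big(-\frac{|\gamma-k|}2e+\bar v\cos2\theta\Big)\Big|\le\chi B-\frac{|\gamma-k|}4\sigma+\sigma\,(e\cdot\bar v)\cos2\theta .
\]
The last term has mean zero.

The Gaussian $\exp(-Y^2/2)$ solves $A''=(Y^2-1)A$. Cutting it off far out, we fix $Y_0$ and $A$ with
\[
\int A^2\ge1,\qquad C_0\epsilon_0\int|A^\sharp|\le\frac{|\gamma-k|\epsilon_0^2}{16}.
\]
We then fix $B$ and set $\kappa=|\gamma-k|\epsilon_0^2/(16\int B)$. For a periodic profile, $M$ times its mean equals its integral divided by $\int B$. Hence, up to $O(\delta)$, the modulus of \eqref{exp2} has a majorant $H$ supported in $Q$ with
\[
\langle H\rangle\le|\bar f|\big(1-4\kappa\chi_1^2+\kappa+\vartheta+C'M^{-1/2}\big).
\]
Choose $N$ so that $\vartheta\le\kappa/2$ and $(1-2\kappa)|\bar f|+|f-\tilde f|\le(1-\kappa)|f|$ in $N$. Given $Q$ and $\eta$, choose $\chi_1$ with $\sup_t\int_{Q_t}(1-\chi_1^2)\,dx$ small. This is possible because $Q$ is tilted. Next take $M$ with $C'M^{-1/2}\le\kappa/2$, and finally take $\delta$ small. Then \eqref{avg} gives \eqref{loc1}.

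By \eqref{exp1} and \eqref{symb}, $\mathsf e[\tilde\n]-\mathsf e[\n]$ is the sum of $c^2\chi_1^2A^2\omega^2|r|^2\cos^2\theta$, a term linear in $\cos\theta$, and $O(\delta)$. The mean of the first two terms is
\[
\frac{\epsilon_0^2\int A^2}{2\int B}\,\omega^2|r|^2\chi_1^2\,|\bar f| .
\]
In view of \eqref{atz0}, this gives \eqref{loc2} if $N$ was chosen small. The proof of \eqref{loc3} is the same.
\end{proof}

\begin{Proposition}\label{prop_step}
Let $\n$ be regular on $I=(t_*,\infty)$, where $t_*\in\R$. Let $f\in C(I;L^1)$ be continuous on $\Omega$, with $f\cdot\n=0$. Let $\eta$ be a positive continuous function on $I$. Then there is a regular map $\tilde\n$ such that, at every time in $I$,
\begin{gather*}
\|\Res[\tilde\n]\|_1\le\|\Res[\n]-f\|_1+(1-\kappa)\|f\|_1+\eta,\\
c_1\|f\|_1-\eta\le E[\tilde\n]-E[\n]\le c_2\|f\|_1+\eta,\\
\|\p\tilde\n-\p\n\|_2^2\le c_2\|f\|_1+\eta,\qquad\|\tilde\n-\n\|_2+\|\tilde\n-\n\|_\infty\le\eta .
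\end{gather*}
Moreover, $\tilde\n=\n$ near each time at which $f(t)=0$.
\end{Proposition}

\begin{proof}
We may take $t_*=0$. For each $z_0$ in the open set $U=\{z\in\Omega:f(z)\ne0\}$, take a neighborhood $N(z_0)\subset U\cap\{t_0/2<t<2t_0\}$ from Lemma \ref{lem_loc}. Consider the cubes of a tilted dyadic grid that have side at most one and lie in some $N(z_0)$. The maximal ones, $Q^1,Q^2,\dots$, cover $U$ and have disjoint interiors. Thus
\[
\sum_i\int_{Q^i_t}|f|\,dx=\|f(t)\|_1\qquad\text{for every }t .
\]
The terms and the sum are continuous in $t$. By Dini's theorem, for each $l\in\mathbb Z$ finitely many cubes meeting $\{2^l\le t\le2^{l+1}\}$ account for the sum on that interval, up to $\eta(t)/(2+2c_1)$. The family of all cubes selected in this way is locally finite in time. We apply Lemma \ref{lem_loc} in each selected cube $Q^i$, with tolerance $2^{-i-1}\min_{Q^i}\eta$, and add the estimates.
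\end{proof}

\section{From subsolutions to weak solutions}

Fix $b=\kappa/(4c_2)$.

\begin{Definition}\label{def_sub}
Let $\En$ be a continuous function on $I=(t_*,\infty)$. A regular map $\n$ is a {\bf subsolution} for $\En$ if its energy gap $G=\En-E[\n]$ satisfies
\[
\|\Res[\n](t)\|_1<b\,G(t)\qquad\text{for all }t\in I .
\]
\end{Definition}

\begin{Lemma}\label{lem_it}
There are constants $c_3\in(0,1)$ and $C$ with the following property. Let $\n$ be a subsolution, and let $\chi:I\to[0,1]$ and $\eta:I\to(0,\infty)$ be continuous. Then there is a subsolution $\tilde\n$ for the same $\En$ such that
\[
\|\tilde\n-\n\|_2+\|\tilde\n-\n\|_\infty\le\eta,\qquad\|\p\tilde\n-\p\n\|_2^2\le CG .
\]
It equals $\n$ near the times at which $\chi=0$. Its gap satisfies $\tilde G\le(1-c_3)G$ at the times at which $\chi=1$.
\end{Lemma}

\begin{proof}
Apply Proposition \ref{prop_step} with $f=\chi\Res[\n]$ and a tolerance $\eta'(t)$, and call the result $\n'$.

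Let $X\in C_c^\infty(\R^3;\R^3)$ be a positive multiple of $(1,0,0)$ on one open half of a ball, and of $(0,1,0)$ on the other half. Then $P_{\n'(t)}X\not\equiv0$. Otherwise $(n_1')^2$ would be an $H^1$ function with a jump. Apply Proposition \ref{prop_step} to $\n'$, with tolerance $\eta'$ and
\[
f=\frac{\kappa b}4\,\chi G\,\frac{P_{\n'}X}{\|P_{\n'}X\|_1}.
\]
Since $c_2(b+\kappa b/4)\le\kappa/2$, the result $\tilde\n$ satisfies
\begin{gather*}
\|\Res[\tilde\n]\|_1\le(1-\kappa\chi)\|\Res[\n]\|_1+\tfrac12\kappa b\chi G+2\eta',\\
\big(1-\tfrac12\kappa\chi\big)G-2\eta'\le\tilde G\le\big(1-\tfrac14c_1\kappa b\chi\big)G+2\eta' .
\end{gather*}
Hence
\[
b\tilde G-\|\Res[\tilde\n]\|_1\ge(1-\kappa)\big(bG-\|\Res[\n]\|_1\big)-2(1+b)\eta' .
\]
All assertions follow for small $\eta'(t)$, with $c_3=c_1\kappa b/8$.
\end{proof}

\begin{Theorem}\label{thm_ci}
{\rm (i)} Let $\n$ be a subsolution for $\En$ on $(0,\infty)$. Suppose that, as $t\to0$, $G(t)\to0$ and $(\n,\n_t)(t)\to(\n_0,\n_1)$ in the $H^1\times L^2$ distance. Then these data have infinitely many global weak solutions with first derivatives in $C([0,\infty);L^2)$ and with energy $\En(t)$ for all $t>0$.

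{\rm (ii)} Let $\n$ be a subsolution for $\En$ on $(-1,\infty)$. Then the conclusion of {\rm (i)} holds for some data within distance $CG(0)^{1/2}$ of $(\n,\n_t)(0)$.
\end{Theorem}

\begin{proof}
(i) Starting from $\n^0=\n$, apply Lemma \ref{lem_it} repeatedly, with $\chi=1$ and $\eta=2^{-l-1}\eta_0\min\{t,1\}$ at step $l$. We obtain subsolutions $\n^l$ with gaps $G_l\le(1-c_3)^lG$ and with $\|\p\n^{l+1}-\p\n^l\|_2^2\le CG_l$. Thus $\n^l$ converges uniformly to a unit field $\n^\infty$. The derivatives converge in $L^2$, locally uniformly in time, and
\[
\|\n^\infty-\n\|_2+\|\n^\infty-\n\|_\infty\le\eta_0\min\{t,1\},\qquad\|\p\n^\infty-\p\n\|_2\le CG(t)^{1/2}.
\]
So $\n^\infty$ attains the data strongly, and $E[\n^\infty]=\En$. Since $\|\Res[\n^l]\|_1\le bG_l$, strong convergence in \eqref{res} gives $\Res[\n^\infty]=0$.

These solutions differ from $\n$, because $E[\n]<\En$. They tend uniformly to $\n$ as $\eta_0\to0$. Hence there are infinitely many of them.

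(ii) Run the same iteration with cutoffs $\chi_l$ that equal $1$ for $t\le2^{-l-1}$ and $0$ for $t\ge2^{-l}$, and with $\eta=2^{-l}G(0)^{1/2}$. Step $l$ changes the map only for $t<2^{-l}$, where all earlier cutoffs equal one. There $G_l\le(1-c_3)^lG$. So the sequence converges as before, to a map with first derivatives in $C((-1,\infty);L^2)$. At $t=0$ the limit has gap zero and lies within $CG(0)^{1/2}$ of $\n$. Near any positive time it equals some $\n^l$. It therefore satisfies the hypotheses of (i) on $(0,\infty)$.
\end{proof}

\section{Construction of approximate solutions}

For a finite energy map, we write $\|\Res[\n]\|\le F(t)$ on $I$ if
\[
|\langle\Res[\n],\psi\rangle|\le\int F(t)\|\psi(t)\|_\infty\,dt\qquad\text{for all }\psi\in C_c^\infty(I\times\R^3;\R^3).
\]
We call $\n$ \emph{uniform} on $I$ if $\p\n\in L^\infty(I;L^2)$ and
\[
\sup_{t,\,t+s\in I}\|\p\n(t+s,\cdot+y)-\p\n(t,\cdot)\|_2\to0\qquad\text{as }(s,y)\to0 .
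\]
In that case $\p\n(t)$ is close in $L^2$ to its spatial mollifications, uniformly in $t$, and these are bounded functions. This gives the following fact.

\medskip\noindent{\bf (U)} If the functions $g_i$ are uniformly bounded and $\sup_t\|g_i(t)\|_2\to0$, then $\sup_t\|g_i\,\p\n(t)\|_2\to0$.

\subsection{The problem with friction}

\begin{Proposition}\label{prop_fr}
Let the data satisfy \eqref{ID}, and let $g>0$. There is a uniform map $\n:[0,\infty)\times\R^3\to\Sp$ with these data such that
\[
\|\Res[\n]\|\le g,\qquad E[\n](t)+g\int_0^t\|\n_t(s)\|_\infty\,ds=E_0\quad\text{for all }t\ge0 .
\]
\end{Proposition}

The penalization and the test functions in Steps 1 and 2 below are adapted from \cite{Sh}. Bounding the defect in the equation by the defect in the energy is the idea behind energy-variational solutions \cite{La2}. The commutator arguments in this section follow the pattern of \cite{DL,CET}.

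\begin{proof}
Let $\rho\ge0$ be an even mollifier on $\R^3$, supported in the unit ball, with $0\le\hat\rho\le1$.

\smallskip\noindent{\bf Step 1. Regularization.} Let $\Phi$ be smooth and radial on $\R^3$, equal to $(|u|-1)^2$ for $|u|\ge\frac12$ and positive for $|u|\le\frac12$. For $h>0$ and $u\in\n_0+L^2$, put $\bar u=\rho_h*u$ and
\[
\mathcal U_h(u)=\int\Big(W(\bar u,\nabla\bar u)+\frac1{2h}|u-\bar u|^2+\frac1{h^4}\Phi(u)\Big)dx .
\]
Then $\mathcal U_h(\n_0)\to\int W(\n_0,\nabla\n_0)\,dx$ as $h\to0$. Let $J_h(v)$ be the projection in $L^2$ of $v/h$ onto the closed convex set $\mathcal B=\{\varphi\in L^2:\|\varphi\|_1\le1\}$. The map $J_h$ is Lipschitz. The inequality that characterizes the projection gives
\begin{equation}\label{J}
\langle J_h(v),v\rangle\ge\langle\varphi,v\rangle-\tfrac h4\|\varphi\|_2^2\qquad\text{for all }\varphi\in\mathcal B .
\end{equation}
In particular $\langle J_h(v),v\rangle\ge0$. The $L^2$ gradient $D\mathcal U_h$ is Lipschitz on bounded sets. Hence the ordinary differential equation
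\begin{equation}\label{ode}
u_{tt}+D\mathcal U_h(u)+gJ_h(u_t)=0,\qquad(u,u_t)(0)=(\n_0,\n_1),
\end{equation}
has a solution, which is global because
\begin{equation}\label{enh}
\tfrac12\|u_t\|_2^2+\mathcal U_h(u)+g\int_0^t\langle J_h(u_t),u_t\rangle\,ds=E_0+o(1).
\end{equation}
It follows that
\[
\|\p\bar u\|_2\le C,\quad\|u-\bar u\|_2\le Ch^{1/2},\quad\|(|u|-1)_+\|_2\le Ch^2,\quad\rho_h*|u|\le1+Ch^{1/2}.
\]
Along a subsequence, $u$ and $\bar u$ converge in $C_{loc}([0,\infty);L^2_{loc})$ to a unit field $\n$, and $(u_t,\nabla\bar u)\rightharpoonup\p\n$ weakly-$*$ in $L^\infty_tL^2_x$. Use \eqref{J} with time dependent $\varphi$, let $h\to0$, and take the supremum over $\varphi$. This gives
\[
\liminf_{h\to0}\int_0^t\langle J_h(u_t),u_t\rangle\,ds\ge\int_0^t\|\n_t\|_\infty\,ds .
\]
So $\int_0^\infty\|\n_t\|_\infty\,dt\le E_0/g$, and the energy defect
\[
D(t)=E_0-E[\n](t)-g\int_0^t\|\n_t\|_\infty\,ds
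\]
is nonnegative for a.e.\ $t$.

\smallskip\noindent{\bf Step 2. The limit equation.} Test \eqref{ode} with $u\times\psi$, and let $r_h=\rho_h*(u\times\psi)-\bar u\times\psi$. Then $|r_h|\le Ch$. By Friedrichs' lemma and the strong convergence of $u$, we have $\nabla r_h\to0$ in $L^2_{t,x}$.

The term containing $\Phi$ vanishes, since $\Phi$ is radial. The other penalty contributes $-h^{-1}\langle u-\bar u,r_h\rangle=O(h^{1/2})$. Since $\|J_h(u_t)\|_1\le1$ and $\|J_h(u_t)\|_2\le C/h$, the friction contributes at most $g(1+Ch)\|\psi(t)\|_\infty$. Therefore
\begin{equation}\label{testh}
\Big|\iint\Big(-(u_t\times u)\cdot\psi_t+\big(W_{p_j}(\bar u,\nabla\bar u)\times\bar u\big)\cdot\p_j\psi+T(\bar u,\nabla\bar u)\cdot\psi\Big)\Big|\le g\int\|\psi\|_\infty dt+o(1).
\end{equation}
The same estimates, with $\psi=\psi(x)$, show that $t\mapsto\int(u_t\times u)\cdot\psi\,dx$ is Lipschitz uniformly in $h$. So $L=\n_t\times\n$ is weakly continuous in $L^2$, with $L(0)=\n_1\times\n_0$. As $\n_t=\n\times L$, the derivative $\p\n$ is weakly continuous and attains the data.

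The first two terms in \eqref{testh} pass to the limit. For the third, choose $K$ with $|T(u,p)|\le KW(u,p)$ for $|u|\le2$. Then $K\|\psi(t)\|_\infty W+\psi\cdot T$ is a nonnegative quadratic form in $p$, so its integral is weakly lower semicontinuous. Together with \eqref{enh}, this yields
\begin{align*}
&\limsup_{h\to0}\iint\psi\cdot\big(T(\n,\nabla\n)-T(\bar u,\nabla\bar u)\big)\\
&\qquad\le K\limsup_{h\to0}\iint\|\psi(t)\|_\infty\big(W(\bar u,\nabla\bar u)-W(\n,\nabla\n)\big)\le K\int\|\psi\|_\infty D\,dt .
\end{align*}
We conclude that
\begin{equation}\label{defect}
\|\Res[\n]\|\le g+KD(t).
\end{equation}

\smallskip\noindent{\bf Step 3. The defect vanishes.} A subscript $\eps$ now denotes convolution in $x$ with $\rho_\eps$. Let $v=\n_\eps$ and $E_\eps=\frac12\|L_\eps\|_2^2+\int W(v,\nabla v)\,dx$. This function is Lipschitz in $t$, and $E_\eps(t)\to E[\n](t)$ for every $t$. Using $v_t=(\n\times L)_\eps$ and the mollification of \eqref{res}, we find $E_\eps'=\int\Res[\n]_\eps\cdot L_\eps\,dx+I_\eps$, where
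\begin{align*}
I_\eps={}&\int\Big(W_\n(v,\nabla v)\cdot(v_t-v\times L_\eps)+\big(T(v,\nabla v)-T(\n,\nabla\n)_\eps\big)\cdot L_\eps\Big)dx\\
&+\int\Big(W_{p_j}(v,\nabla v)\cdot\mathcal C_j-\mathcal C_j'\cdot\p_jL_\eps\Big)dx,\\
\mathcal C_j={}&\p_j(v_t-v\times L_\eps)=\int\p_j\rho_\eps(x-y)\,\big(\n(y)-v(x)\big)\times\big(L(y)-L_\eps(x)\big)dy,\\
\mathcal C_j'={}&\big(W_{p_j}(\n,\nabla\n)\times\n\big)_\eps-W_{p_j}(v,\nabla v)\times v .
\end{align*}
Fix a time at which $\|L\|_\infty=\|\n_t\|_\infty$ is finite. Let $\Gamma=(\mathcal M|\nabla\n|^{3/2})^{2/3}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Then $\|\Gamma\|_2\le C$. The Sobolev--Poincar\'e inequality gives $\big(\fint_{B_\eps(x)}|\n-v(x)|^3\big)^{1/3}\le C\eps\Gamma(x)$. By H\"older's inequality,
\[
|\mathcal C_j|\le C\Gamma o_\eps,\qquad|\mathcal C_j'|\le C\eps\Gamma^2,\qquad\eps|\nabla L_\eps|\le Co_\eps,\qquad o_\eps(x):=\Big(\fint_{B_\eps(x)}|L-L_\eps(x)|^{3/2}\Big)^{2/3}.
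\]
Here $o_\eps\le2\|L\|_\infty$, and $o_\eps\to0$ a.e. So the second integral in $I_\eps$ tends to zero by dominated convergence. The first tends to zero because $\nabla v\to\nabla\n$ in $L^2$, while $v$, $v_t$ and $L_\eps$ converge boundedly a.e. Thus
\begin{equation}\label{Ieps}
|I_\eps(t)|\le C\|\n_t(t)\|_\infty,\qquad I_\eps(t)\to0\quad\text{for a.e. }t .
\end{equation}
By \eqref{defect}, $\|\Res[\n]_\eps(t)\|_1\le g+KD(t)$ for a.e.\ $t$. Hence, for all $0\le s\le t$,
\[
\big|E[\n](t)-E[\n](s)\big|\le\int_s^t(g+KD)\|\n_t\|_\infty\,dt' .
\]
So $E[\n]$ is continuous, and $\p\n\in C([0,\infty);L^2)$ by (L). Taking $s=0$, we obtain
\[
0\le D(t)\le K\int_0^tD\,\|\n_t\|_\infty\,dt' .
\]
Gr\"onwall's inequality gives $D\equiv0$.

\smallskip\noindent{\bf Step 4. Uniformity for large times.} By \eqref{Ieps}, $|E_\eps'|\le C\|\n_t\|_\infty$, which is integrable on $(0,\infty)$. So $E_\eps\to E[\n]$ uniformly on $[0,\infty)$.

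Put $\n^y=\n(t,\cdot-y)$. We have $\int W(\n,\nabla\n)\,dx=\iint\rho_\eps(y)W(\n^y,\nabla\n^y)\,dy\,dx$ and
\[
W(\n^y,\nabla\n^y)\ge W(\n^y,\nabla v)+W_{p_j}(\n^y,\nabla v)\cdot\p_j(\n^y-v)+\tfrac{k_0}2|\nabla\n^y-\nabla v|^2 .
\]
If the first argument $\n^y$ is replaced by $v$ on the right, the middle term integrates to zero in $y$. Using also $0\le\hat\rho\le1$, we get
\[
\tfrac12\|L-L_\eps\|_2^2+\tfrac{k_0}2\|\nabla\n-\nabla v\|_2^2\le E[\n]-E_\eps+C\Delta_\eps(\n(t)),\qquad\Delta_\eps(\n)=\sup_{|y|\le\eps}\big\||\n^y-v|\,|\nabla v|\big\|_2 .
\]
As $t\to\infty$, $\n(t)$ converges uniformly to a map $\n_\infty$ with $\nabla\n_\infty\in L^2$. For fixed $\eps$, both $\nabla v$ and $\n^y-v$ converge uniformly, and $\|\n^y-v\|_2\le C\eps$. Therefore $\limsup_{t\to\infty}\Delta_\eps(\n(t))\le\Delta_\eps(\n_\infty)$. The right side tends to zero with $\eps$.

So for any $\eta>0$ there are $\eps$ and $t_1$ such that $(L,\nabla\n)$ is within $\eta$ of $(L_\eps,\nabla v)$ in $L^2$ for all $t\ge t_1$. The pair $(L_\eps,\nabla v)$ is bounded, and its space-time derivatives are bounded in $L^2$ uniformly in $t$. On bounded time intervals $\p\n$ is continuous in $L^2$. Since $\n_t=\n\times L$, the map $\n$ is uniform.
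\end{proof}

\subsection{Approximation by regular maps}

\begin{Proposition}\label{prop_sm}
Let $I=\R$ or $I=(0,\infty)$. Let $\n$ be a uniform unit field on $I$ with $\|\Res[\n]\|\le F(t)$, where $F$ is bounded. Let $\ell>0$ be smooth on $I$, with
\[
s(t):=\ell+|\ell'|+\ell|\ell''|\le1,
\]
and with $\ell(t)\le t/2$ if $I=(0,\infty)$. Assume that $\|\p^2\n(t')\|_1\le\Lambda$ whenever $t\in{\rm supp}\,\ell'$ and $|t'-t|\le\ell(t)$. Then there is a regular map $\m$ on $I$ such that, at every time $t$,
\begin{gather*}
\|\m-\n\|_2+\|\p\m-\p\n\|_2+\big|E[\m]-E[\n]\big|\le\varpi(s(t)),\\
\|\Res[\m](t)\|_1\le\sup_{|t'-t|\le\ell(t)}F(t')+\varpi(s(t)).
\end{gather*}
The function $\varpi$ depends on $\n$ and $\Lambda$ but not on $\ell$, and $\varpi(s)\to0$ as $s\to0$.
\end{Proposition}

\begin{proof}
We write $o(1)$ for any quantity bounded by such a $\varpi(s(t))$. In this proof $\rho\geq 0$ is an even mollifier on $\R^{1+3}$, supported in the unit ball.

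\smallskip\noindent{\bf Step 1. Mollification.} Let $\pi:\R^3\to\R^3$ be smooth, with $\pi(u)=u/|u|$ for $|u|\ge\frac12$. Substituting $\pi(u)$ in \eqref{res2} defines an operator
\[
\tilde\Res[u]=\p_\mu\big(\tilde a^{\mu\nu}(u)\p_\nu u\big)+\tilde T(u,\nabla u)
\]
with smooth coefficients, where $\tilde T$ is quadratic in $\nabla u$. Clearly $\tilde\Res[\n]=\Res[\n]$. Put
\[
u(z)=\int\rho(y)\,\n\big(z-\ell(t)y\big)\,dy .
\]
Then $|u|\le1$, $|\p u|\le C/\ell$ and $|\p^2u|\le C/\ell^2$. Write $\n^y=\n(z-\ell y)$. Since $\n$ is uniform and $\rho$ is even,
\begin{equation}\label{diff}
\|\p u-\p\n\|_2=o(1),\qquad\sup_{|y|\le1}\big\|\ell^{-1}(u-\n^y)-y\cdot\p\n\big\|_2=o(1).
\end{equation}

First let $\ell$ be constant. Then $\tilde\Res[u]-\rho_\ell*\Res[\n]$ is the sum of $\tilde T(u,\nabla u)-\rho_\ell*\tilde T(\n,\nabla\n)$ and
\[
\big(D\tilde a^{\mu\nu}(u)\p_\mu u\big)\p_\nu u+\int\p_\mu\rho(y)\,\frac{\tilde a^{\mu\nu}(u)-\tilde a^{\mu\nu}(\n^y)}\ell\,\p_\nu\n^y\,dy .
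\]
By \eqref{diff} and (U), the difference of the $\tilde T$ terms is $o(1)$ in $L^1$. For the same reason, the quotient in the integral equals $D\tilde a^{\mu\nu}(\n)(y\cdot\p\n)$ up to $o(1)$ in $L^2$. Since $\int y_{\mu'}\p_\mu\rho\,dy=-\delta_{\mu\mu'}$, the two displayed terms cancel up to $o(1)$ in $L^1$.

For variable $\ell$, compare $u$ at time $t$ with the mollification at the constant scale $\ell(t)$. The two functions agree at that time. Their first derivatives differ by $C|\ell'|$ in $L^2$. Their second derivatives differ by $C\Lambda(|\ell'|+\ell|\ell''|)$ in $L^1$; for the term with $\ell''$ we use $\int y\rho\,dy=0$. Thus in all cases
\begin{equation}\label{Ru}
\|\tilde\Res[u](t)\|_1\le\sup_{|t'-t|\le\ell(t)}F(t')+o(1),\qquad\|\p(\pi(u))-\p\n\|_2=o(1).
\end{equation}
The same formulas show that $\tilde\Res[u]\in C(I;L^1)$ and $\p(\pi(u))\in C(I;L^2)$. Finally, let $\Sigma_t=\{x:|u(t,x)|\le\frac12\}$. By \eqref{diff} with $y=0$,
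\begin{equation}\label{bad}
|\Sigma_t|\le4\|u-\n\|_2^2=\ell^2\,o(1).
\end{equation}

\smallskip\noindent{\bf Step 2. A random perturbation.} By Vitali's covering lemma, we cover $\{|u|\le\frac14\}$ by axis-parallel cubes $K_i\subset\R^{1+3}$ such that the cubes $\frac15K_i$ are disjoint. The centers $(t_i,x_i)$ lie in this set, and the half-sides are $r_i=c\,\ell(t_i)$. If the constant $c$ is small, then $|u|\le\frac38$ on $2K_i$, and each $2K_i$ meets a bounded number of the others. Take cutoffs $\chi_i$ at scale $r_i$, equal to one on $K_i$ and supported in $2K_i$. Set
\[
v=u+\sum_i\chi_i(z)\Big(a_i+A_i\frac{x-x_i}{r_i}\Big).
\]
The entries of the vectors $a_i$ and of the matrices $A_i$ are independent and uniformly distributed in $[-c',c']$. We fix $c'$ so that $|v-u|\le\frac18$ always. We claim that, for a constant $C_1$ and some choice of the parameters,
\begin{equation}\label{Xi}
X_i:=\sup_t\ r_i^{-3}\int_{(K_i)_t}|v|^{-9/4}dx\le C_1\qquad\text{for all }i .
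\end{equation}

Rescale $K_i$ to $[-1,1]^4$, and condition on all parameters except $a_i$ and $A_i$. The rescaled $v$ is Lipschitz with a fixed constant. For $\sigma=2^{-l}$ with $l\geq0$, let $S_\sigma(t)$ be the measure of $\{x\in[-1,1]^3:|v(t,x)|\le\sigma\}$. The difference $v(t,x)-v(t,x')$ depends only on $A_i$, and it has density at most $C|x-x'|^{-3}$. Given $A_i$, the value $v(t,x)$ has bounded density. Hence
\[
\mathbb E\,S_{C\sigma}(t)^2\le C\sigma^3\iint\min\Big\{1,\frac{\sigma^3}{|x-x'|^3}\Big\}dx\,dx'\le C(1+l)\,\sigma^6 .
\]
By the Lipschitz bound, $\sup_tS_\sigma(t)$ is at most the maximum of $S_{C\sigma}$ over a net of $C/\sigma$ times. So $\mathbb E\sup_tS_\sigma\le C(1+l)^{1/2}\sigma^{5/2}$, and
\[
\mathbb EX_i\le C+C\sum_{l\ge0}2^{9l/4}(1+l)^{1/2}2^{-5l/2}\le C .
\]
The event $\{X_i>C_1\}$ therefore has probability at most $C/C_1$. It depends only on the parameters of neighboring cubes.

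We use the Lov\'asz local lemma \cite[Chapter 5]{AS}. It states the following. Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but $N$ of the others, with ${\rm e}\,p(N+1)\le1$. Then with positive probability none of them occurs. Thus, for large $C_1$, any finite number of the conditions \eqref{Xi} can be met together. By Fatou's lemma each condition defines a closed subset of the compact product space of parameters. So all of them can be met together.

\smallskip\noindent{\bf Step 3. Projection.} Put $\m=v/|v|$. It is smooth on $\Omega=\{v\ne0\}$, and it equals $\pi(u)$ where $|u|>\frac12$. Outside $\bigcup K_i$ we have $|v|\ge\frac18$. By \eqref{Xi}, the set $\Omega$ has full measure in every time slice. Moreover
\[
|\p\m|^2+|\p^2\m|\le C\ell^{-2}|v|^{-2}.
\]
The maps $v/(|v|^2+\iota)^{1/2}$ obey the same bound for all $\iota\in(0,1)$. Letting $\iota\to0$ shows that the pointwise derivatives of $\m$ are its distributional derivatives.

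If $K_i$ meets the slice at time $t$, then $(2K_i)_t\subset\Sigma_t$. So \eqref{Xi}, the bounded overlap and \eqref{bad} give
\[
\int_{\Sigma_t}\big(|\p\m|^2+|\p^2\m|+|\p u|^2+|\p^2u|\big)dx\le C\ell^{-2}|\Sigma_t|=o(1).
\]
Also $|\m-\n|\le C|u-\n|$. With \eqref{Ru} and (U), this proves the stated estimates.

It remains to check continuity in time. For $t$ in a compact interval, the sets $\Sigma_t$ lie in a fixed ball, since $u$ is Lipschitz there and $u-\n\in L^2_{t,x}$. The differences $\p\m-\p(\pi(u))$ and $\Res[\m]-\tilde\Res[u]$ are supported in this ball. They are bounded in $L^{9/4}$ and $L^{9/8}$, respectively, and they are continuous on $\Omega$. By Vitali's convergence theorem they are continuous in time with values in $L^2$ and $L^1$. So $\m$ is regular.
\end{proof}

\section{Construction of global weak solutions}

To attain prescribed data strongly, we need the residual to vanish at $t=0$. The next lemma is the only place where \eqref{ID2} is used.

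\begin{Lemma}\label{lem_start}
Assume \eqref{ID} and \eqref{ID2}. There is a unit field $\n$ on $[0,1]\times\R^3$ with the given data such that $\p\n\in C([0,1];L^2)$, $\p^2\n\in C([0,1];L^1)$ and $\Res[\n](0)=0$.
\end{Lemma}

\begin{proof}
For $\Theta\in\R^3$, let $O(\Theta)$ be the exponential of the skew map $X\mapsto X\times\Theta$. Its first and second derivatives are bounded on $\R^3$. Put $L_0=\n_1\times\n_0$, so that $L_0\in L^2$ and $\nabla L_0\in L^1$. Let $\Theta^0=t\,\rho_t*L_0$, with a spatial mollifier $\rho$.

Then $\p\Theta^0\in C([0,1];L^2)$, with value $(L_0,0)$ at $t=0$. Each second derivative of $\Theta^0$ is a sum of terms $t^{-3}\mathcal K(\cdot/t)*\p_jL_0$ with $\mathcal K\in C_c^\infty$. It therefore lies in $C([0,1];L^1)$. By the chain rule, $O(\Theta^0)\n_0$ has all the required properties except possibly the last. Let $R_0\in L^1$ be its residual at $t=0$. Note that $R_0\perp\n_0$.

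Write $-R_0=\sum_lR_l$ with $R_l\in C_c^\infty$ for $l\geq1$ and $\sum_l\|R_l\|_1<\infty$. Take $\varsigma\in C_c^\infty(\R)$ with $\varsigma(t)=t^2/2$ near zero. Take $t_l\in(0,1)$ with $\sum_lt_l(\|R_l\|_{W^{2,1}}+\|R_l\|_{H^1})<\infty$. Set
\[
\Theta^1=\sum_lt_l^2\,\varsigma(t/t_l)\,R_l(x),\qquad\n=O(\Theta^0+\Theta^1)\,\n_0 .
\]
Then $\Theta^1$ has the same continuity properties as $\Theta^0$. At $t=0$ it vanishes with all derivatives up to order two, except that $\Theta^1_{tt}=-R_0$. So it changes $\n_{tt}(0)$ by $-\n_0\times R_0$, and it changes the residual at $t=0$ by $-(\n_0\times R_0)\times\n_0=-R_0$.
\end{proof}

We will concatenate maps in time with matching values of $(\n,\n_t)$. This creates no new term in \eqref{res}, because $\n_t\times\n$ remains continuous.

\begin{proof}[Proof of Theorem \ref{thm_main}]
An equilibrium is its own solution, so assume that the data are not an equilibrium. Fix $0<g_1\le b\eps/4$. If $\n_1=0$, take $g_1$ so small that the bound $\|\Res[\n_0]\|\le g_1$ fails for the static map $\n_0$.

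\smallskip\noindent{\bf Step 1. Losing some energy.} For $t_0<\min\{1,\tau/2\}$, let $\n$ be given by Lemma \ref{lem_start} on $[0,t_0]$. Continue it on $[t_0,\tau/2]$ by Proposition \ref{prop_fr} with $g=g_1$. If $t_0$ is small, then $\|\Res[\n]\|\le g_1$ and $E[\n]\le E_0+\eps/4$ on $[0,\tau/2]$. We claim that also
\begin{equation}\label{loss}
E[\n](\tau/2)<E_0\qquad\text{for small }t_0 .
\end{equation}
Otherwise there are $t_0^i\to0$ and corresponding maps $\n^i$ with
\[
g_1\int_{t_0^i}^{\tau/2}\|\n^i_t\|_\infty\,dt\le E[\n^i](t_0^i)-E_0\to0 .
\]
For $\psi\in C_c^\infty(\R^3;\R^3)$, the functions $t\mapsto\int(\n^i_t\times\n^i)\cdot\psi\,dx$ are uniformly Lipschitz and tend to zero in $L^1(0,\tau/2)$. Their common value at $t=0$ is therefore zero, so $\n_1=0$. Moreover $\n^i(t)\to\n_0$ in $L^2_{loc}$ and $\limsup E[\n^i](t)\le E_0$. By (L), $\p\n^i(t)\to(0,\nabla\n_0)$ in $L^2$. Passing to the limit in \eqref{res} gives $\|\Res[\n_0]\|\le g_1$. This contradicts the choice of $g_1$ and proves \eqref{loss}.

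\smallskip\noindent{\bf Step 2. A global subsolution.} Fix such a $t_0$. Continue $\n$ for $t\ge\tau/2$ by Proposition \ref{prop_fr} with
\[
g=g_2:=\min\Big\{g_1,\ \frac b2\big(E_0-E[\n](\tau/2)\big)\Big\}.
\]
The resulting map is uniform on $[0,\infty)$. It satisfies $\|\Res[\n]\|\le F$, where $F=\|\Res[\n](t)\|_1$ on $[0,t_0]$, $F=g_1$ on $(t_0,\tau/2]$, and $F=g_2$ afterwards. In particular $F(t)\to0$ as $t\to0$.

Let $\ell_0$ be smooth and positive on $(0,\infty)$, equal to $t^2$ near zero and constant for $t\ge t_0/2$. Apply Proposition \ref{prop_sm} with $\ell=\iota\ell_0$. Then $s(t)\to0$ as $t\to0$, and $\sup_ts(t)\to0$ as $\iota\to0$. For small $\iota$ we obtain a regular map $\m$ that attains the data strongly. The continuous function $H=E[\m]+b^{-1}\|\Res[\m]\|_1$ satisfies
\[
H<E_0+\eps\ \text{ on }(0,\infty),\qquad H<E_0\ \text{ on }[\tau,\infty),\qquad H(t)\to E_0\ \text{ as }t\to0 .
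\]
So there is a continuous function $\En:[0,\infty)\to[E_0,E_0+\eps]$ with $\En>H$ on $(0,\infty)$, and with $\En=E_0$ at $t=0$ and for $t\ge\tau$. The map $\m$ is a subsolution for $\En$, and its gap tends to zero as $t\to0$. Theorem \ref{thm_ci}(i) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_dense}]
Let $g\in(0,1)$. Apply Proposition \ref{prop_fr} to $(\n_0,\n_1)$ and to $(\n_0,-\n_1)$, and reverse time in the second map. Joining the two gives a uniform map $\n$ on $\R$ that takes the given data at $t=0$, with $\|\Res[\n]\|\le g$ and $E[\n]\le E_0$.

Apply Proposition \ref{prop_sm} with a constant $\ell$ so small that $\varpi(\ell)\le g$. The resulting regular map $\m$ is a subsolution for the constant $\En=E_0+2g+2g/b$, and its gap satisfies $G(0)\le Cg$. By Theorem \ref{thm_ci}(ii), some data within distance $Cg^{1/2}$ of $(\n_0,\n_1)$ have infinitely many global weak solutions with energy identically equal to $\En$. Since $g$ is arbitrary, the theorem follows.
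\end{proof}

\appendix
\section{The expansions in the proof of Lemma \ref{lem_loc}}\label{app}

We verify \eqref{exp1}--\eqref{exp3} for the map defined in \eqref{ansatz}. Constants in $O(\delta^l)$ may depend on every parameter except $\delta$. We write $\mathcal O$ for any term bounded by $C'M^{1/2}\chi B(Y)+O(\delta)$, with $C'$ independent of $M$ and $\delta$.

\paragraph{Step 1. The waveguide.} We have $\m=\n+\delta^2\chi VP_\n h+O(\delta^4)$, and each derivative costs at most $\delta^{-1}$. Hence
\[
\p\m=\p\n+O(\delta),\qquad\p_\mu\p_\nu\m=\p_\mu\p_\nu\n+\chi V''\,\p_\mu y\,\p_\nu y\,P_\n h+O(\delta).
\]
Since $a^{\mu\nu}(\n)P_\n=a^{\mu\nu}(\n)$ and $V''=MB-1$, formula \eqref{res2} gives
\begin{equation}\label{A1}
\Res[\m]-\Res[\n]+\chi\tilde f=M\chi B\tilde f+O(\delta).
\end{equation}
On ${\rm supp}\,\chi_1$, the equations for $\phi$ and $y$ give
\begin{equation}\label{A2}
q(\m;\zeta)=-2\delta^2(\gamma-k)(\n\cdot\xi)(\xi\cdot P_\n h)V+O(\delta^4),\qquad q(\m;\zeta,\p y)=O(\delta^2).
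\end{equation}

\paragraph{Step 2. The wave.} Since $\lambda=\lambda_0\delta^{-2}$,
\begin{equation}\label{A3}
\begin{gathered}
w=-\frac c\lambda\chi_1A\sin\theta\;r+O(\delta^3),\qquad\p_\mu w=-c\chi_1A\cos\theta\;\zeta_\mu r+O(\delta),\\
\p_\mu\p_\nu w=c\lambda\chi_1A\sin\theta\;\zeta_\mu\zeta_\nu r+O(\delta^{-1}).
\end{gathered}
\end{equation}
Write $\tilde\n=\m+w+w_0\m$, where $w_0=\sqrt{1-|w|^2}-1$. Then $w_0=O(\delta^4)$, $\p w_0=O(\delta^2)$ and $\p^2w_0=O(1)$. This proves \eqref{exp1}.

The term $(\p^2w_0)\m$ does not contribute to the residual at order one, because $a^{\mu\nu}(\m)\m=0$. Terms bounded by $C|\p\m||\p w|$ are of type $\mathcal O$. So Taylor expansion of \eqref{res2} gives
\begin{equation}\label{A4}
\begin{gathered}
\Res[\tilde\n]-\Res[\m]=a^{\mu\nu}(\m)\p_\mu\p_\nu w+\mathcal Q+\mathcal O,\\
\mathcal Q=\big(Da^{\mu\nu}(\n)w\big)\p_\mu\p_\nu w+\big(Da^{\mu\nu}(\n)\p_\mu w\big)\p_\nu w+T(\n,\nabla w).
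\end{gathered}
\end{equation}

\paragraph{Step 3. The quadratic terms.} By \eqref{A3} and $c^2\chi_1^2A^2=M|\bar f|\sigma$,
\[
\mathcal Q=M|\bar f|\,\sigma\Big(\cos2\theta\;\zeta_\mu\zeta_\nu\big(Da^{\mu\nu}(\n)r\big)r+\cos^2\theta\;T(\n,r\otimes\xi)\Big)+O(\delta).
\]
We replace $\n$, $\zeta$ and $r$ by their values at $z_0$. By \eqref{atz0} the bracket becomes $-\frac12|\gamma-k|e+\bar v\cos2\theta$, where $|\bar v|\le C_0$. The error is at most $\vartheta M|\bar f|\chi B$, with $\vartheta$ as in \eqref{exp3}. Replacing $\tilde f$ by $|\bar f|e$ on the right of \eqref{A1} causes an error of the same kind.

\paragraph{Step 4. The linear term.} Let
\[
\Box=\p_t^2-k\Delta-(\gamma-k)m_im_j\p_i\p_j .
\]
The first identity in \eqref{symb} is an identity between cubic forms in $\zeta$. It therefore applies to the symmetric tensor $\p^3\Psi$. The terms in which a derivative falls on $\Pi(\m)$ are bounded by $C|\p\m||\p^2\Psi|+O(\delta^2)$. Thus
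\[
a^{\mu\nu}(\m)\p_\mu\p_\nu w=\big(\Pi(\m)\,\Box\nabla\Psi\big)\times\m+\mathcal O .
\]
Sorting the three derivatives of $\Psi$ by the factor on which they fall, we get
\begin{align*}
\Box\nabla\Psi=c\chi_1\Big\{&\lambda A\sin\theta\;q(\m;\zeta)\xi-\delta^{-1}A'\cos\theta\,\big(q(\m;\zeta)\nabla y+2q(\m;\zeta,\p y)\xi\big)\\
&-\lambda_0^{-1}A''\sin\theta\,\big(q(\m;\p y)\xi+2q(\m;\zeta,\p y)\nabla y\big)\Big\}+\mathcal O .
\end{align*}
The remainder contains the terms with a derivative on $\chi_1$, $\p\phi$ or $\p y$, and the term with $A'''$. By \eqref{A2},
\[
\Box\nabla\Psi=\frac c{\lambda_0}\chi_1\sin\theta\,\Big(-2\lambda_0^2(\gamma-k)(\n\cdot\xi)(\xi\cdot P_\n h)\,VA-q(\n;\p y)A''\Big)\xi+\mathcal O .
\]
At $z_0$ we have $(\gamma-k)(\n\cdot\xi)(\xi\cdot P_\n h)=|\gamma-k||\bar f|/\beta$ and $q(\n;\p y)=-k$. By the definitions of $\lambda_0$ and $V$, the bracket with coefficients frozen at $z_0$ equals
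\[
k\Big(A''-\big(1-M^{-1}\big)(Y^2-1)A\Big)=kA^\sharp+kM^{-1}(Y^2-1)A
\]
on the period centered at $Y=0$. Now $\lambda_0^2V$ is bounded on ${\rm supp}\,A$ independently of $M$, and
\[
\frac c{\lambda_0}=\epsilon_0M|\bar f|\Big(\frac{|\gamma-k|}{k\beta}\Big)^{1/2}.
\]
Therefore
\[
\big|a^{\mu\nu}(\m)\p_\mu\p_\nu w\big|\le M|\bar f|\,\chi\big(C_0\epsilon_0|A^\sharp|+\vartheta B\big)+\mathcal O .
\]
Combining this with \eqref{A1}, \eqref{A4} and Step 3 proves \eqref{exp2} and \eqref{exp3}.\qed

\begin{thebibliography}{99}\small

\bibitem{AH} G. Al\`\i\ and J. K. Hunter, Orientation waves in a director field with rotational inertia, \emph{Kinet. Relat. Models} 2 (2009), 1--37.

\bibitem{AS} N. Alon and J. H. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem{BeZ} F. Bethuel and X. Zheng, Density of smooth functions between two manifolds in Sobolev spaces, \emph{J. Funct. Anal.} 80 (1988), 60--75.

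\bibitem{BC} A. Bressan and G. Chen, Lipschitz metrics for a class of nonlinear wave equations, \emph{Arch. Ration. Mech. Anal.} 226 (2017), 1303--1343.

\bibitem{BCZ} A. Bressan, G. Chen and Q. Zhang, Unique conservative solutions to a variational wave equation, \emph{Arch. Ration. Mech. Anal.} 217 (2015), 1069--1101.

\bibitem{BZ} A. Bressan and Y. Zheng, Conservative solutions to a nonlinear variational wave equation, \emph{Comm. Math. Phys.} 266 (2006), 471--497.

\bibitem{BV} T. Buckmaster and V. Vicol, Nonuniqueness of weak solutions to the Navier--Stokes equation, \emph{Ann. of Math.} 189 (2019), 101--144.

\bibitem{CCD} H. Cai, G. Chen and Y. Du, Uniqueness and regularity of conservative solution to a wave system modeling nematic liquid crystal, \emph{J. Math. Pures Appl.} 117 (2018), 185--220.

\bibitem{CCS} H. Cai, G. Chen and Y. Shen, Lipschitz optimal transport metric for a wave system modeling nematic liquid crystals, arXiv:2304.11535.

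\bibitem{CZZ} G. Chen, P. Zhang and Y. Zheng, Energy conservative solutions to a nonlinear wave system of nematic liquid crystals, \emph{Commun. Pure Appl. Anal.} 12 (2013), 1445--1468.

\bibitem{CET} P. Constantin, W. E and E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994), 207--209.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, \emph{Arch. Ration. Mech. Anal.} 195 (2010), 225--260.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989), 511--547.

\bibitem{DCL} Y. Du, G. Chen and J. Liu, The almost global existence to classical solution for a 3-D wave equation of nematic liquid-crystals, arXiv:1208.0246.

\bibitem{FRSZ} E. Feireisl, E. Rocca, G. Schimperna and A. Zarnescu, On a hyperbolic system arising in liquid crystals modeling, arXiv:1610.07828.

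\bibitem{GHZ} R. T. Glassey, J. K. Hunter and Y. Zheng, Singularities of a variational wave equation, \emph{J. Differential Equations} 129 (1996), 49--78.

\bibitem{HKL} R. Hardt, D. Kinderlehrer and F.-H. Lin, Stable defects of minimizers of constrained variational principles, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 5 (1988), 297--322.

\bibitem{HW} Y. Hu and G. Wang, Singularity for a multidimensional variational wave equation arising from nematic liquid crystals, arXiv:1910.08671.

\bibitem{HL} C. Huneau and J. Luk, High-frequency backreaction for the Einstein equations under polarized $\mathbb U(1)$-symmetry, \emph{Duke Math. J.} 167 (2018), 3315--3402.

\bibitem{HS} J. K. Hunter and R. Saxton, Dynamics of director fields, \emph{SIAM J. Appl. Math.} 51 (1991), 1498--1521.

\bibitem{La1} R. Lasarzik, Measure-valued solutions to the Ericksen--Leslie model equipped with the Oseen--Frank energy, arXiv:1711.04638.

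\bibitem{La2} R. Lasarzik, Energy-variational structure in evolution equations, arXiv:2503.11438.

\bibitem{MQ} S. Mao and P. Qu, Non-uniqueness for the nonlinear dynamical Lam\'e system, arXiv:2502.07385.

\bibitem{QZ} P. Qu and M. Zhang, Sharp non-uniqueness of weak solutions to the semilinear wave equation, arXiv:2609.15442.

\bibitem{Sh} J. Shatah, Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model, \emph{Comm. Pure Appl. Math.} 41 (1988), 459--469.

\bibitem{SW} L. Sz\'ekelyhidi Jr. and E. Wiedemann, Young measures generated by ideal incompressible fluid flows, \emph{Arch. Ration. Mech. Anal.} 206 (2012), 333--366.

\bibitem{Wi} E. Wiedemann, Existence of weak solutions for the incompressible Euler equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011), 727--730.

\bibitem{ZZ} P. Zhang and Y. Zheng, Energy conservative solutions to a one-dimensional full variational wave system, \emph{Comm. Pure Appl. Math.} 65 (2012), 683--726.

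\end{thebibliography}
\end{document}
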